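\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textheight=25cm,textwidth=16cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\BF}[1]{{\bf\boldmath #1\unboldmath}}
\newcommand{\scs}{\mathrm{scs}}
\newcommand{\GF}{\mathbb{F}_2}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}

\title{Approximating shortest common supersequences\\ within a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A common supersequence of a set of words is a word from which each of them can be obtained by erasing letters. If the words have total length $N$, a common supersequence at most $\sqrt N$ times longer than a shortest one is easy to find. On the other side, the strongest published lower bound, proved by Jiang and Li in 1995, only excludes a small power of a logarithm. In this paper, we show that a polynomial ratio is unavoidable: unless NP has randomized subexponential algorithms, there is a constant $\delta>0$ such that no polynomial-time algorithm achieves ratio $N^\delta$. Part of the proof resembles a counting argument of Aracena, Gadouleau, Richard and Salinas for supersequences of permutations. We construct words that check linear equations, at many scales at once, and no conjecture on probabilistically checkable proofs is needed. We then extend the result to permutations of a common alphabet, and to precedence-constrained class sequencing.
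\end{abstract}

\section{Introduction}

A word $u$ is a \BF{subsequence} of a word $w$, written $u\preceq w$, if $u$ is obtained by erasing some letters of $w$. A \BF{common supersequence} of a finite set $\mathcal S$ of words is a word $w$ with $u\preceq w$ for all $u\in\mathcal S$, and we write
\[
\scs(\mathcal S):=\min\{|w| : u\preceq w\text{ for all }u\in\mathcal S\}.
\]
The \BF{shortest common supersequence problem} (\BF{SCS} for short) asks for a word attaining this minimum.

The problem is classical. Maier \cite{M78} proved that it is NP-hard, and R\"aih\"a and Ukkonen \cite{RU81} that it remains so over two letters. It occurs in data compression, planning and computational biology (see \cite{JL95}), in scheduling \cite{BKN00,T04,DS25}, and in the asynchronous dynamics of Boolean networks \cite{AGRS20}.

For a small example, take the three cyclic shifts $123$, $231$ and $312$. They are all contained in $12312$. No shorter word works, since each pair of letters must appear in both orders, so at most one letter can appear only once. The fact that all the cyclic shifts of a word fit in a word less than twice as long will play a central role below.

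\begin{definition}
The \BF{size} $N$ of an instance $\mathcal S$ is the total length of its words. We say that SCS can be \BF{approximated within} $\alpha$ if some polynomial-time algorithm always returns a common supersequence of length at most $\alpha\cdot\scs(\mathcal S)$.
\end{definition}

Suppose that $\mathcal S$ has $k$ words, uses $q$ letters, and has maximum word length $\ell$. Concatenating the words gives a solution of length $N$, and repeating the alphabet $\ell$ times gives one of length $q\ell$. Since $\scs(\mathcal S)\geq\max(q,\ell)$, the better of the two is within $\min(k,q,\sqrt N)$ of the optimum. The reference lower bound is far smaller.

\begin{theorem}[Jiang and Li \cite{JL95}]\label{thm:JL}
SCS cannot be approximated within a constant unless $\mathrm P=\mathrm{NP}$. Moreover, for some $c>0$, it cannot be approximated within $(\log k)^c$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.
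\end{theorem}

In the same paper, Jiang and Li obtained a polynomial lower bound for the dual problem of longest common subsequences. Whether SCS is also hard within a polynomial factor has remained open. Further hardness results are known for scheduling problems that generalize SCS \cite{BKN00,T04}, and the difficulty of SCS has recently served as a hypothesis for other lower bounds \cite{DS25}. To our knowledge, however, no published result for SCS itself excludes even a polylogarithmic ratio.

Our main result answers the question.

\begin{theorem}\label{thm:main1}
Unless $\mathrm{NP}\subseteq\bigcap_{\gamma>0}\mathrm{BPTIME}(2^{n^\gamma})$, there is a constant $\delta>0$ such that SCS cannot be approximated within $N^\delta$.
\end{theorem}

The best ratio for SCS is thus $N^{\Theta(1)}$. The hypothesis is the one used by Khot \cite{K06}. It is stronger than $\mathrm P\neq\mathrm{NP}$, and weaker than the randomized exponential time hypothesis. Note that the usual amplification methods, products and parallel repetition, stop at ratios of the form $N^{o(1)}$, and that polynomial ratios are often derived from the sliding scale conjecture \cite{BGLR93}. The only hardness result used here is H\aa stad's theorem on linear equations, with a fixed error.

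Our second result shows that repeated letters are not the source of the difficulty. For permutations, the exact problem is known to be NP-hard \cite{BZ23}.

\begin{theorem}\label{thm:main2}
Theorem~\ref{thm:main1} remains true when all the words are permutations of the same alphabet.
\end{theorem}

Part of the proof resembles an argument of Aracena, Gadouleau, Richard and Salinas \cite{AGRS20}, who showed that a small set of permutations can require a supersequence of quadratic length. They cut each permutation into blocks, arranged by cyclic shifts. By the pigeonhole principle, a short supersequence has a short factor holding blocks of many permutations, and a short factor cannot hold many different blocks. Our scheme is similar, but our blocks encode a system of equations. If the system has a good solution, then suitable shifts make the blocks of all the words fit together. If it has none, then no short factor holds many of them.

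Three ideas are borrowed from other work. The substitution of words for letters in Section~\ref{sec:substitution} is a randomized form of the product of Jiang and Li \cite{JL95}. Merging several equations by a random linear combination is standard in algebraic proof systems \cite{LFKN92}. Shortening a list of candidates by evaluating polynomials at random points is close in spirit to the method of \cite{BGKS20}.

Section~\ref{sec:preliminaries} fixes the notation and introduces two operations on random words, scans and substitutions. In Section~\ref{sec:hardness} we use them to prove a quantitative form of Theorem~\ref{thm:main1}. Section~\ref{sec:extensions} contains the proof of Theorem~\ref{thm:main2} and two applications, and Section~\ref{sec:conclusion} lists some open questions.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Basic definitions and notations}

We write $[n]=\{1,\dots,n\}$, and logarithms are in base $2$. A \BF{factor} of a word is a subsequence formed by consecutive letters. The \BF{greedy embedding} of $u$ in $w$ matches each letter of $u$, in turn, to its first occurrence after the previous match. It succeeds if and only if $u\preceq w$.

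A \BF{random word} $s$ is a probability distribution on finitely many words, its \BF{outcomes}. A word $w$ \BF{covers} $s$ if it contains every outcome of $s$ as a subsequence, and it \BF{accepts} $s$ if $\Pr[s\preceq w]\geq 1/4$.

A \BF{weighted alphabet} $(\Sigma,\mu)$ gives a positive weight $\mu(z)$ to each letter $z$. The weight $\mu(w)$ of a word is the sum of the weights of its letters, and $w$ is \BF{light} if $\mu(w)\leq1$. When a word is considered over a smaller alphabet, its other letters are erased.

We shall use three times the following case of inclusion--exclusion. If $p$ sets have size at least $x$, and any two of them share at most $y$ elements, then their union has size at least
\begin{equation}\label{eq:union}
px-p^2y/2.
\end{equation}

A \BF{system of size $n$} is a list of at most $n$ equations $x_a+x_b+x_c=\beta$ over $\GF$, in the variables $x_1,\dots,x_n$. Let $\eta:=2^{-300}$. The system is \BF{positive} if some assignment satisfies at least a fraction $1-\eta$ of the equations, and \BF{negative} if none satisfies more than a fraction $1/2+\eta$.

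\begin{theorem}[H\aa stad \cite{H01}]\label{thm:hastad}
There is a polynomial-time reduction sending satisfiable Boolean formulas to positive systems, and unsatisfiable ones to negative systems.
\end{theorem}

Complementing all the variables changes the truth value of every equation. Hence, in a negative system, every assignment satisfies a fraction between $1/2-\eta$ and $1/2+\eta$ of the equations.

\subsection{Scans}

Our first operation lets a word guess a value. The word lists one block for each possible value, and the guess is the shift with which it is embedded in the supersequence.

\begin{definition}[Scans]
Let $B\geq64$ be even and let $G\geq8$ be an integer. Let $\Omega$ be a finite set of \BF{seeds}, and let $H$ be an $\GF$-vector space of dimension $d\geq1$ with a fixed basis. For $\zz\in\mathbb Z^d$, let $\bar\zz\in H$ be its reduction modulo $2$. Suppose that we are given a random word $u(\sigma,j)$ over $(\Sigma,\mu)$, called a \BF{block}, for each $\sigma\in\Omega$ and $j\in H$. The \BF{scan} of these blocks is the random word
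\[
\prod_{\zz\in[B]^d}\#\,u(\sigma,\bar\zz).
\]
The concatenation is in lexicographic order, $\sigma$ is drawn once and uniformly, and the $T:=B^d$ blocks are then drawn independently. The \BF{tick} $\#$ is a new letter with $\mu(\#):=1/G$. The alphabet of the scan is weighted by $\nu:=8\mu/T$.

Given words $U(\tau)$ over $\Sigma$, one for each $\tau\in H$, their \BF{sweep} is the word $\prod_{\zz\in\{0,\dots,B\}^d}\#\,U(\bar\zz)$.
\end{definition}

\begin{lemma}\label{lem:sweep}
Suppose that, for each seed $\sigma$, there is $j^*\in H$ such that $U(\tau)$ covers $u(\sigma,j^*+\tau)$ for all $\tau\in H$. Then the sweep covers the scan.
\end{lemma}

\begin{proof}
Fix $\sigma$, and let $\mathbf e\in\{0,1\}^d$ satisfy $\bar{\mathbf e}=j^*$. Embed the tick and the block of index $\zz$ in the piece of the sweep of index $\zz-\mathbf e$. This index is in $\{0,\dots,B\}^d$, and translations preserve the lexicographic order.
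\end{proof}

The next lemma resembles the pigeonhole step of \cite{AGRS20}. Given a scan and a word $v$, we say that a seed $\sigma$ is \BF{open} for $v$ if $\Pr[u(\sigma,j)\preceq v]\geq1/2$ for some $j\in H$.

\begin{lemma}\label{lem:scan}
Consider at most $2^G$ scans with the same $B$, $G$, $\Omega$, $H$, $\Sigma$, $\mu$ and tick. Let $w$ be light for $\nu$. There is a set of at most $G^3$ words over $\Sigma$, light for $\mu$ and called \BF{windows}, with the following property: for each scan accepted by $w$, there is a window for which at least $|\Omega|/G^2$ seeds are open.
\end{lemma}

\begin{proof}
We have $\mu(w)\leq T/8$, so $w$ has at most $GT/8$ ticks. For each tick of $w$, at position $p$, let $w_p$ be the longest factor that starts at position $p+1$ and is light for $\mu$.

Fix a scan and a seed $\sigma$, and suppose that $\sigma$ is open for $w_p$ for fewer than $T/2$ ticks $p$. Embed the scan greedily in $w$, revealing its blocks one at a time. Call a block \emph{slow} if its tick is matched at position $p$ and the block is not a subsequence of $w_p$.

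If the embedding succeeds, then the slow blocks span disjoint factors of $\mu$-weight greater than $1$, so at most $T/8$ blocks are slow. Moreover, distinct blocks use distinct ticks, so at least $T/2$ blocks start at a tick $p$ such that $\sigma$ is not open for $w_p$. Whatever the earlier blocks are, such a block is slow with probability at least $1/2$. By Hoeffding's inequality, the embedding therefore succeeds with probability at most
\[
\Pr[\mathrm{Bin}(T/2,1/2)\leq T/8]\leq e^{-T/16}<1/8.
\]

Now suppose that $w$ accepts the scan. By the above, at least $|\Omega|/8$ seeds are open for at least $T/2$ ticks each. Thus, on average over the ticks $p$, the fraction of seeds that are open for $w_p$ is at least
\[
\frac18\cdot\frac{T/2}{GT/8}=\frac1{2G}.
\]
Hence, for at least a fraction $1/(4G)$ of the ticks, this fraction is at least $1/(4G)\geq1/G^2$. A random sample of $G^3$ ticks misses all of them with probability at most $e^{-G^2/4}<2^{-G}$. So some sample works for all the accepted scans, and we take the corresponding words $w_p$ as windows.
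\end{proof}

\subsection{Substitutions}\label{sec:substitution}

Our second operation multiplies lower bounds.

\begin{definition}[Substitutions]
Let $s$ be a random word over $\Sigma$, and let $S_z$ be a random word for each $z\in\Sigma$. The \BF{$P$-fold substitution} of the $S_z$ in $s$ is obtained as follows. Draw $s$, and replace each occurrence of a letter $z$ by $P$ fresh independent copies of $S_z$. In these copies, each letter $y$ is changed to $(z,y)$, and $z$ is called its \BF{tag}.
\end{definition}

Clearly, if $W$ covers $s$ and each $W_z$ covers $S_z$, then the $P$-fold substitution of the $W_z$ in $W$ covers that of the $S_z$ in $s$. In the other direction we have the following.

\begin{lemma}\label{lem:substitution}
Suppose that the outcomes of $s$ have length at most $\ell$. For each $z$, let $h_z>0$ be such that $\Pr[S_z\preceq v]\leq1/2$ whenever $|v|<h_z$. Let $S$ be the $P$-fold substitution of the $S_z$ in $s$. Then, for every word $w$, there is a word $\tilde w=z_1\dots z_p$ over $\Sigma$ such that
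\[
\sum_{i=1}^p h_{z_i}\leq|w|\qquad\text{and}\qquad\Pr[S\preceq w]\leq\Pr[s\preceq\tilde w]+\ell2^{-P}.
\]
\end{lemma}

\begin{proof}
For each $z$, mark every $\lceil h_z\rceil$th letter among the letters of $w$ with tag $z$. Let $\tilde w$ be the sequence of the tags of the marked letters. The first inequality is immediate.

Fix an outcome of $s$ and embed $S$ greedily in $w$, revealing the copies one at a time. From any position, fewer than $h_z$ letters with tag $z$ come before the next marked letter with tag $z$ (or before the end of $w$, if there is none). So a copy of $S_z$ is embedded without reaching this letter with probability at most $1/2$, whatever happened before. This occurs for all the $P$ copies of some letter of $s$ with probability at most $\ell2^{-P}$. If it occurs for no letter of $s$ and $S\preceq w$, then each occurrence of a letter $z$ in $s$ reaches a new marked letter with tag $z$, and thus $s\preceq\tilde w$.
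\end{proof}

\section{Polynomial hardness}\label{sec:hardness}

Let us first describe the strategy. We build words that test a linear equation in $n$ unknowns over a field of size $Q$, by splitting it recursively into shorter equations. Each step of the recursion is a scan, so it multiplies the length by $Q^{O(1)}$, while the gap between true and false equations stays at $Q^{\Omega(1)}$. As there are about $\log n$ steps, this gap is not polynomial in the length.

We therefore square the size of the field as the recursion goes down. The letters introduced at a step with field size $Q$ then occur only $Q^{O(1)}$ times in the whole word, since the earlier steps are much shorter. We shall prove that, for a negative system, a supersequence must use too many letters from \emph{some} step, by a factor $Q^{\Omega(1)}$ for the field of that step. We do not control which step this is. Finally, we substitute the construction in itself, more deeply for the letters that come from small fields, so that every step yields the same polynomial gap.

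\subsection{Checkers for linear equations}

Let $F$ be a field of characteristic $2$ and size $Q$. A \BF{claim} in dimension $r$ is a pair $(\varphi,y)\in F^r\times F$. A pair $(\xi,\rho)\in F^r\times F$ \BF{satisfies} it if $y=\langle\varphi,\xi\rangle+\rho$.

\begin{definition}[Checkers]
An \BF{$(F,r)$-checker with bound $M$} consists of a weighted alphabet, a random word $s(\varphi,y)$ for each claim, and a word $W(\xi,\rho)$ for each pair, such that:
\begin{enumerate}
\item[(C)] $W(\xi,\rho)$ covers $s(\varphi,y)$ whenever $(\xi,\rho)$ satisfies $(\varphi,y)$;
\item[(S)] for every light word $w$, there is a list of at most $M$ pairs such that, whenever $w$ accepts $s(\varphi,y)$, some pair of the list satisfies $(\varphi,y)$.
\end{enumerate}
\end{definition}

We give three constructions. In each of them, the words $s(\varphi,y)$ are scans with parameters $B$ and $G$, and the words $W(\xi,\rho)$ are sweeps. Property (C) comes from Lemma~\ref{lem:sweep} and property (S) from Lemma~\ref{lem:scan}. In order to apply the latter, we assume throughout this subsection that the checker being built has at most $2^G$ claims. The weights given for new letters are those used in the blocks, before the rescaling by $8/T$. Letters of a previously built checker keep, in the blocks, the weights they have in that checker.

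The first construction deals with one unknown.

\begin{lemma}\label{lem:base}
If $Q>G^{14}$, there is an $(F,1)$-checker with bound $G^{20}$.
\end{lemma}

\begin{proof}
The letters are the \emph{points} $(\psi,j)\in F^2$, of weight $1/(GQ)$, and the \emph{triples} $(a,\kappa,v)\in F^3$, of weight $1/(GQ^2)$. The seeds are the pairs $(a,\psi)\in F^2$, and $H:=F$. The block of the claim $(\varphi,y)$ is the two-letter word
\[
u\big((a,\psi),j\big):=(\psi,j)\,(a,\varphi-a\psi,y-aj).
\]
Given $(\xi,\rho)$, let $U(\tau)$ list all the points $(\psi,\psi\xi+\tau)$ and then all the triples $(a,\kappa,\kappa\xi+\rho-a\tau)$. Then (C) holds, with $j^*=\psi\xi$.

For (S), fix a window. Let $J$ be its set of points and $\Lambda$ its set of triples, so that $|J|\leq GQ$ and $|\Lambda|\leq GQ^2$. Call a claim \emph{present} if at least $Q^2/G^2$ of its seeds are open for the window. Remove from $J$ every point whose first coordinate is shared by more than $G^4$ points. This concerns fewer than $Q/G^3$ values of $\psi$. For a present claim $c=(\varphi,y)$, let
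\[
\Lambda_c:=\Lambda\cap\{(a,\varphi-a\psi,y-aj): a\neq0,\ (\psi,j)\in J\}.
\]
Distinct seeds with $a\neq0$ give distinct triples, so
\[
|\Lambda_c|\geq Q^2/G^2-Q^2/G^3-Q\geq Q^2/G^3.
\]

Say that two present claims $c,c'$ are \emph{close} if $|\Lambda_c\cap\Lambda_{c'}|\geq Q^2/G^9$. Take a maximal set $\mathcal C$ of present claims, no two of them close. Then $|\mathcal C|<2G^4$, since otherwise \eqref{eq:union} gives $|\Lambda|\geq2GQ^2-2Q^2/G>GQ^2$.

Let $c\notin\mathcal C$ be present, and let $c'\in\mathcal C$ be close to it. Each triple $(a,\kappa,v)$ in $\Lambda_c\cap\Lambda_{c'}$ gives two points $p,p'\in J$ with
\[
c=(\kappa,v)+ap,\qquad c'=(\kappa,v)+ap'.
\]
Since $c\neq c'$, we have $p\neq p'$, and the pair $(p,p')$ determines the triple. Thus at least $Q^2/G^9$ ordered pairs of points of $J$ have the same direction as $c-c'$. There are at most $G^{11}$ such directions. The vertical one is not among them, because it is the direction of at most $G^5Q<Q^2/G^9$ pairs.

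Hence the present claims lie on at most $2G^4(G^{11}+1)$ non-vertical lines $y=\varphi\xi+\rho$. Collecting these lines over the $G^3$ windows gives a list of size at most $G^{20}$.
\end{proof}

The second construction increases the dimension, at the price of a longer list.

\begin{lemma}\label{lem:split}
Let $m\geq2$. From an $(F,r)$-checker with bound $M$ we obtain an $(F,mr)$-checker with bound $G^3M^m$.
\end{lemma}

\begin{proof}
Let $s'$ and $W'$ be the words of the given checker. Write $\varphi=(\varphi_1,\dots,\varphi_m)$ and $\xi=(\xi_1,\dots,\xi_m)$, with parts in $F^r$. There is a single seed, and $H:=F^{m-1}$. For $j,\tau\in H$, set $j_m:=y-\sum_{i<m}j_i$ and $\tau_m:=\rho-\sum_{i<m}\tau_i$, and define
\[
u(j):=s'(\varphi_1,j_1)\cdots s'(\varphi_m,j_m),\qquad U(\tau):=W'(\xi_1,\tau_1)\cdots W'(\xi_m,\tau_m),
\]
where the $m$ random words are independent. Then (C) holds, with $j^*=(\langle\varphi_i,\xi_i\rangle)_{i<m}$.

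If the seed is open for a window, then for some $j$ this window accepts all the $s'(\varphi_i,j_i)$. So $j_i=\langle\varphi_i,\xi_i\rangle+\rho_i$ for some pairs $(\xi_i,\rho_i)$ in the list of the window. Summing over $i$, we see that $(\varphi,y)$ is satisfied by $((\xi_1,\dots,\xi_m),\sum_i\rho_i)$. There are at most $M^m$ such pairs for each window.
\end{proof}

The third construction shortens the list and moves to a smaller field.

\begin{lemma}\label{lem:prune}
Let $F'$ be the quadratic extension of $F$, and let $t$ and $\lambda$ be positive integers. Suppose that
\[
G^2M\leq G^{\lambda t},\qquad 3(t+1)M<Q^2,\qquad 2(r+1)G^{2\lambda+1}<Q.
\]
From an $(F',r+t+1)$-checker with bound $M$ we obtain an $(F,r)$-checker with bound $2G^{\lambda+4}$.
\end{lemma}

\begin{proof}
Let $s'$ and $W'$ be the words of the given checker. We regard a pair $(\xi,\rho)$ as a vector $\zeta\in F^{r+1}$, and we associate with it the polynomial $f_\zeta(X):=\sum_{i=1}^{r+1}\zeta_iX^i$.

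The new letters are the triples $(l,b,v)\in[t]\times F^2$, of weight $1/(GQ)$. The seeds are the vectors $(b_1,\dots,b_t)\in F^t$, and $H:=F^t$. Given a claim $(\varphi,y)$ and a seed, we define $t+1$ linear forms in the $r+t+1$ variables $(\zeta,\tau)$:
\[
L_0(\zeta,\tau):=\langle\varphi,\xi\rangle+\rho,\qquad L_l(\zeta,\tau):=f_\zeta(b_l)+\tau_l\quad(l\in[t]).
\]
For $j\in H$, we put $j_0:=y$. The block for this seed and $j$ is
\[
(1,b_1,j_1)\cdots(t,b_t,j_t)\ s'\Big(\sum_{l=0}^ta^{l+1}L_l,\ \sum_{l=0}^ta^{l+1}j_l\Big),
\]
where a form is identified with its vector of coefficients, and where $a\in F'$ is uniform and drawn afresh in each block. The word $U(\tau)$ lists, for $l=1,\dots,t$, all the letters $(l,b,f_\zeta(b)+\tau_l)$ with $b\in F$, and ends with $W'((\zeta,\tau),0)$. Then (C) holds, with $j^*=(f_\zeta(b_l))_{l\in[t]}$.

For (S), fix a window. Let $J$ be the set of the $(b,v)$ such that some letter $(l,b,v)$ occurs in it, so that $|J|\leq GQ$. Let $\mathcal L$ be the list of the window for the given checker. Choose an $F$-linear map $\pi:F'\to F$ that is the identity on $F$. For each pair $((\zeta',\tau'),\rho')$ in $\mathcal L$, we call $(\pi\zeta',\pi\tau')$ a \emph{candidate}, where $\pi$ is applied coordinatewise. There are at most $M$ candidates.

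Consider a claim, a seed that is open for the window, and a value $j$ witnessing this. For at least $Q^2/3$ values of $a$, the window accepts the last part of the block. Since $Q^2/3>(t+1)M$, one pair of $\mathcal L$ satisfies
\[
\sum_{l=0}^ta^{l+1}\big(j_l-L_l(\zeta',\tau')\big)=\rho'
\]
for more than $t+1$ values of $a$. This is then an identity of polynomials in $a$, so $j_l=L_l(\zeta',\tau')$ for all $l$. The forms $L_l$ and the values $j_l$ are defined over $F$. Applying $\pi$, we get a candidate $(\zeta,\tau)$ such that
\begin{equation}\label{eq:candidate}
\zeta\text{ satisfies }(\varphi,y)\qquad\text{and}\qquad(b_l,f_\zeta(b_l)+\tau_l)\in J\quad\text{for all }l\in[t].
\end{equation}

Now suppose that at least a fraction $G^{-2}$ of the seeds of the claim are open. Then a single candidate satisfies \eqref{eq:candidate} for at least a fraction $1/(G^2M)\geq G^{-\lambda t}$ of the seeds. The $b_l$ are independent, so for some $l$ the graph of the polynomial $f_\zeta+\tau_l$ meets $J$ in at least $Q/G^\lambda$ points.

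Fewer than $2G^{\lambda+1}$ polynomials of degree at most $r+1$ have this property. Indeed, two of their graphs share at most $r+1$ points, so otherwise \eqref{eq:union} would give
\[
|J|\geq2GQ-2(r+1)G^{2\lambda+2}>GQ.
\]
These polynomials depend only on the window, and $f_\zeta+\tau_l$ determines $\zeta$. Thus each window contributes fewer than $2G^{\lambda+1}$ pairs to the list.
\end{proof}

\subsection{A weighted instance}

We now stack these constructions and connect them with a system of equations.

\begin{proposition}\label{pro:weighted}
For every integer $m\geq3$, there are a constant $0<\eps<1$ and a randomized algorithm with the following properties. Given a system of sufficiently large size $n$, it computes a power of two $h_0$, with
\[
n\leq h_0\leq2^{O(n^{1/\log(m-1)}\log^2n)},
\]
and a description of a random word $s$ over a weighted alphabet $(\Sigma,\mu)$. The description is computed, and $s$ can be sampled, in time $h_0^{O(1)}$. Let $P:=\log h_0+2$, and call a word $z_1\dots z_p$ \BF{cheap} if
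\[
P\sum_{i=1}^p\mu(z_i)^{1-\eps}\leq1.
\]
Then:
\begin{enumerate}
\item[(i)] $|\Sigma|<h_0$, all the weights lie in $[1/h_0,1/2]$, and every outcome of $s$ is cheap;
\item[(ii)] if the system is positive then, with probability $1-o(1)$, some cheap word covers $s$;
\item[(iii)] if the system is negative then, with probability $1-o(1)$, no light word accepts $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We fix the constants
\[
t:=4m,\qquad A:=20t+24,\qquad E:=(m+1)A,\qquad B:=100\,tE.
\]
Let $R:=\lceil\log n/\log(m-1)\rceil$. For $0\leq i\leq R$, let
\[
G_i:=2^{2^i\lceil\log n\rceil^2},\qquad Q_i:=G_i^E,
\]
and let $F_i$ be the field of size $Q_i$. Thus $G_{i+1}=G_i^2$, the field $F_{i+1}$ is the quadratic extension of $F_i$, and $G_0$ exceeds every fixed power of $n$. A scan built over $F_i$, with parameters $B$ and $G_i$, is said to have \emph{level} $i$.

Let $r_R:=t+1$ and $r_i:=mr_{i+1}-t-1$ for $i<R$. By induction $r_i\geq(m-1)r_{i+1}\geq t+1$, so $r_0\geq n$. All the dimensions below are at most $(t+1)m^R=O(n^2)$, so a checker over $F_i$ has at most $2^{G_i}$ claims.

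\begin{claim}\label{claim:tower}
For each $0\leq i\leq R$, there is an $(F_i,r_i)$-checker with bound $G_i^A$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:tower}]
For $i=R$, apply Lemma~\ref{lem:base} and then Lemma~\ref{lem:split} with $t+1$ parts, both at level $R$. The bound is $G_R^{3+20(t+1)}\leq G_R^A$.

Let $i<R$, and apply Lemma~\ref{lem:split} with $m$ parts, at level $i+1$, to the checker obtained for $i+1$. This gives an $(F_{i+1},r_i+t+1)$-checker with bound $M=G_i^{6+2Am}$. Then apply Lemma~\ref{lem:prune} at level $i$, with $\lambda:=A/2+1$. Its first hypothesis holds because $8+2Am\leq2Am+4m=\lambda t$. The second holds because $Q_i^2=G_i^{2Am+2A}$, and the third because $2\lambda+1=A+3$ and $E\geq4A$. The resulting bound is $2G_i^{A/2+5}\leq G_i^A$.
\end{proof}

Write $F:=F_0$, $Q:=Q_0$, $G:=G_0$ and $D:=\log Q$. Fix a basis $\omega_1,\dots,\omega_D$ of $F$ over $\GF$. Let $Z$ be the set of the sums of at most $D/100$ distinct basis elements. The usual entropy bound gives $|Z|\leq Q^{1/10}$.

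Let $\theta$ be a sequence of $D$ equations $x_{a_l}+x_{b_l}+x_{c_l}=\beta_l$ of the system. For $\xi\in F^{r_0}$, we define
\[
e_\theta(\xi):=\sum_{l=1}^D\omega_l(\xi_{a_l}+\xi_{b_l}+\xi_{c_l}+\beta_l)=\langle\varphi_\theta,\xi\rangle+y_\theta,
\]
where $\varphi_\theta$ collects the coefficients and $y_\theta$ is the constant term. The algorithm draws a list $\Theta$ of $Q$ such sequences, choosing all their equations uniformly and independently. This is its only use of randomness.

\begin{claim}\label{claim:sample}
The following holds with probability $1-o(1)$. If the system is positive, there is $x\in F^{r_0}$ with $e_\theta(x)\in Z$ for all $\theta\in\Theta$. If it is negative then, for all $\xi\in F^{r_0}$ and $v\in F$, fewer than $\sqrt Q$ members of $\Theta$ satisfy $e_\theta(\xi)=v$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:sample}]
In the positive case, let $x$ be an assignment violating at most a fraction $\eta$ of the equations, padded with zeros. A random $\theta$ contains more than $D/100$ violated equations with probability at most $2^D\eta^{D/100}=Q^{-2}$. A union bound over $\Theta$ concludes.

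In the negative case, fix $\xi$ and $v$, and let $\chi:F\to\GF$ be $\GF$-linear. The expectation of $(-1)^{\chi(e_\theta(\xi))}$ is a product of $D$ factors, one for each $l$. If $\chi(\omega_l)=1$, the $l$th factor is the bias of a random equation under the assignment $x_a:=\chi(\omega_l\xi_a)$, so its absolute value is at most $2\eta$. By Fourier inversion,
\[
\Pr_\theta[e_\theta(\xi)=v]\leq\frac1Q\sum_\chi(2\eta)^{|\{l:\chi(\omega_l)=1\}|}=\Big(\frac12+\eta\Big)^D\leq Q^{-9/10}.
\]
Hence at least $\sqrt Q$ members of $\Theta$ give the value $v$ with probability at most $(e\sqrt Q\cdot Q^{-9/10})^{\sqrt Q}\leq2^{-\sqrt Q}$. Only the first $n$ coordinates of $\xi$ matter, and $Q^{n+1}2^{-\sqrt Q}=o(1)$.
\end{proof}

Let $s'$ and $W'$ be the words of the $(F,r_0)$-checker of Claim~\ref{claim:tower}. We define $s$ as one last scan, of level $0$. Its seeds are the members of $\Theta$, and $H:=F$. There is a new letter $\langle v\rangle$ for each $v\in F$, of weight $1/(G|Z|)$, and the blocks are
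\[
u(\theta,j):=\langle j+y_\theta\rangle\ s'(\varphi_\theta,j).
\]
We write $(\Sigma,\mu)$ for the weighted alphabet of this scan. From now on we assume the conclusion of Claim~\ref{claim:sample}.

If the system is positive, let $U(\tau)$ list the letters $\langle v+\tau\rangle$ for $v\in Z$, followed by $W'(x,\tau)$. By Lemma~\ref{lem:sweep}, with $j^*=\langle\varphi_\theta,x\rangle$, the sweep $W$ of these words covers $s$.

If the system is negative, consider any window. It contains at most $G|Z|$ new letters, and its list for the checker has at most $G^A$ pairs. If $\theta$ is open, then the letter $\langle e_\theta(\xi)+\rho\rangle$ occurs in the window for some listed pair $(\xi,\rho)$. Thus the fraction of open seeds is less than
\[
G^{A+1}|Z|\,Q^{-1/2}\leq G^{A+1-2E/5}<G^{-2}.
\]
By Lemma~\ref{lem:scan}, no light word accepts $s$. This proves (iii).

It remains to estimate the weights. The word $s$ is built from $2R+3$ nested scans, with at most three at each level, and the level does not decrease when we go inwards. Each letter of $\Sigma$ is introduced by exactly one of these scans, as its tick or as a new letter of its blocks. Let $C:=\lceil1+2E+6tE\log B\rceil$.

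\begin{claim}\label{claim:weights}
Consider one of these scans, of level $i$. Each letter that it introduces has weight between $G_i^{-C}$ and $1/2$. The occurrences of these letters have total weight at most $G_i^{-4/5}$ in every outcome of $s$, and also in $W$ when the system is positive.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:weights}]
A scan of level $i'$ has $d\leq t\log Q_{i'}$. So the dimensions $d$ of the given scan and of those enclosing it sum to at most $6t\log Q_i=6tE\log G_i$. A letter that it introduces starts with a weight between $1/(G_iQ_i^2)$ and $1/G_i$, which each of these scans multiplies by $8/B^d$. This gives the first assertion.

A scan or a sweep has at most $(B+1)^d$ pieces, each made of a tick followed by a block or by a word $U(\tau)$. In all four constructions, a piece contains at most $t+1$ words of the previous checker. In a piece of the given scan or of its sweep, the tick and the new letters have total initial weight at most $(t+1)/G_i$. Hence the total weight that we are estimating is at most
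\[
\frac1{G_i}\,\big(8(t+1)\big)^{2R+3}\Big(1+\frac1B\Big)^{6tE\log G_i}.
\]
The middle factor is $n^{O(1)}\leq G_i^{1/10}$. By the choice of $B$, the last one is at most $e^{0.06\log G_i}\leq G_i^{1/10}$.
\end{proof}

Set $h_0:=G_R^C$ and $\eps:=1/(5C)$. The bounds on $h_0$ follow from $2^R\leq2n^{1/\log(m-1)}$. Each scan introduces $O(Q_R^3)$ letters, so $|\Sigma|<h_0$. A letter introduced at level $i$ satisfies $\mu(z)^{1-\eps}\leq G_i^{1/5}\mu(z)$. So, in an outcome of $s$ or in $W$, the sum of the $\mu(z)^{1-\eps}$ is at most $(2R+3)G_0^{-3/5}$. This is less than $1/P$, since $P=n^{O(1)}$. We have proved (i) and (ii).

Finally, a cheap word is light, so the outcomes of $s$ have length at most $h_0$. The fields can be constructed by exhaustive search, and all the other steps are explicit. This gives the running time.
\end{proof}

\subsection{From weights to length}

The next step removes the weights. A letter of weight $\mu(z)$ is replaced by a smaller copy of the whole construction, whose scale is proportional to $\mu(z)$.

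\begin{proposition}\label{pro:length}
Let $s$ satisfy condition (i) of Proposition~\ref{pro:weighted}, and let $h:=h_0^2$ and $Y:=2h_0^{2-\eps}$. There is a random word $S$, which can be sampled in time $h^{O(1)}$, with outcomes of length at most $Y$ over at most $h^{\log h}$ letters, such that:
\begin{enumerate}
\item[(a)] if some cheap word covers $s$, then some word of length at most $Y$ covers $S$;
\item[(b)] if no light word accepts $s$, then $\Pr[S\preceq w]\leq1/2$ for every word $w$ with $|w|<h$.
\end{enumerate}
\end{proposition}

\begin{proof}
We define a random word $S(g)$ for each rational $g\geq1$. If $g<h_0$, then $S(g)$ is a fixed letter repeated $\lceil g\rceil$ times. If $g\geq h_0$, then $S(g)$ is the $P$-fold substitution of the words $S(g\mu(z))$ in $s$. This is well defined, because $1\leq g\mu(z)\leq g/2$. We take $S:=S(h)$. The recursion has depth at most $\log h$, which gives the bound on the alphabet.

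Let $Y(g):=2h_0^\eps g^{1-\eps}$, so that $Y(h)=Y$. For $g<h_0$ we have $\lceil g\rceil\leq Y(g)$. For $g\geq h_0$ and any cheap word $z_1\dots z_p$, we have
\[
P\sum_{i=1}^pY(g\mu(z_i))=Y(g)\cdot P\sum_{i=1}^p\mu(z_i)^{1-\eps}\leq Y(g).
\]
Applied to the outcomes of $s$, this shows by induction that the outcomes of $S(g)$ have length at most $Y(g)$, and the sampling time follows. Applied to a cheap word covering $s$, it shows that $S(g)$ is covered by a word of length at most $Y(g)$. This proves (a).

For (b), we show by induction that $\Pr[S(g)\preceq w]\leq1/2$ whenever $|w|<g$. This is clear for $g<h_0$. Otherwise, apply Lemma~\ref{lem:substitution} with $h_z:=g\mu(z)$ and $\ell:=h_0$. The word $\tilde w$ satisfies $\mu(\tilde w)\leq|w|/g<1$, so it does not accept $s$. Therefore
\[
\Pr[S(g)\preceq w]\leq\frac14+h_02^{-P}=\frac12.\qedhere
\]
\end{proof}

The word $S$ has far too many outcomes to be written down. As in \cite{AGRS20}, a small subfamily is already hard, and here a random one will do. We obtain the following quantitative form of Theorem~\ref{thm:main1}.

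\begin{theorem}\label{thm:quantitative}
For every $\gamma>0$, there is $\delta>0$ with the following property. If SCS can be approximated within $N^\delta$, then the satisfiability of formulas of size $n_0$ can be decided with bounded error in randomized time $2^{O(n_0^\gamma)}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:hastad}, a formula of size $n_0$ gives a system of size $n$, where we may assume $n_0\leq n\leq n_0^c$ for an absolute constant $c$. Choose $m\geq3$ with $c/\log(m-1)<\gamma$. Apply Propositions~\ref{pro:weighted} and~\ref{pro:length}, and let $\mathcal S$ consist of $h^2$ independent samples of $S$. Its size is $N\leq h^2Y\leq2h_0^6$, and it is computed in time $h_0^{O(1)}=2^{O(n_0^\gamma)}$.

If the formula is satisfiable, then $\scs(\mathcal S)\leq Y$ with probability $1-o(1)$. Suppose that it is not. With probability $1-o(1)$, the conclusion of (b) holds. Then each of the at most $2^{h\log^2h}$ words of length less than $h$ contains all the samples with probability at most $2^{-h^2}$. Hence $\scs(\mathcal S)\geq h$ with probability $1-o(1)$.

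Let $\delta:=\eps/7$. For large $n_0$ we have
\[
N^\delta Y\leq(2h_0^6)^{\eps/7}\cdot2h_0^{2-\eps}<h.
\]
So we run the approximation algorithm on $\mathcal S$, and we declare the formula satisfiable if and only if the returned word is shorter than $h$.
\end{proof}

If SCS can be approximated within $N^\delta$ for every $\delta>0$, then this conclusion holds for every $\gamma>0$. Since satisfiability is NP-complete, Theorem~\ref{thm:main1} follows.

\section{Refinements and extensions}\label{sec:extensions}

\subsection{Permutations}

One more substitution removes the repeated letters, and only costs a logarithmic factor in the gap.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $S$, $h$ and $Y$ be as in the proof of Theorem~\ref{thm:quantitative}. Set
\[
\ell:=2h,\qquad P':=\log(8\ell),\qquad L:=8(P'\ell)^2.
\]
For each letter $z$ of $S$, let $S_z$ be a single letter drawn uniformly from $[L]$. Let $S'$ be the $P'$-fold substitution of the $S_z$ in $S$. Its outcomes have length at most $P'\ell$, so it has a repeated letter with probability at most $(P'\ell)^2/(2L)=1/16$.

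Draw $(hL)^2$ independent samples of $S'$, and discard those with a repeated letter. Restrict the alphabet to the letters that occur in the remaining words. Complete each of these words to a permutation, by appending its missing letters in a fixed order. The resulting instance $\mathcal S'$ has size $h^{O(1)}$.

Suppose that a word of length at most $Y$ covers $S$. Since $12\dots L$ covers each $S_z$, a word of length at most $P'LY$ covers $S'$. This word contains every letter of the restricted alphabet. Appending that alphabet to it, in the fixed order, gives $\scs(\mathcal S')\leq2P'LY$.

Suppose now that the conclusion of (b) holds, and let $|w|<hL/2$. Lemma~\ref{lem:substitution} applies with $h_z:=L/2$ and gives $|\tilde w|<h$, so $\Pr[S'\preceq w]\leq1/2+1/8$. A sample is therefore discarded or contained in $w$ with probability at most $11/16$. There are $2^{O(hL\log^2h)}$ such words $w$, so $\scs(\mathcal S')\geq hL/2$ with probability $1-o(1)$.

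The ratio between the two bounds is $h_0^\eps/(8P')$, which is at least a fixed positive power of the size of $\mathcal S'$. We conclude as in Theorem~\ref{thm:quantitative}.
\end{proof}

\subsection{Class sequencing and Boolean networks}

In the \BF{precedence-constrained class sequencing} problem \cite{T04}, we are given a partially ordered set of jobs, each belonging to a class. We look for a linear extension with as few runs as possible, where a run is a maximal sequence of consecutive jobs of the same class.

Regard each word of $\mathcal S$ as a chain of jobs, with the letters as classes. If the words are permutations, a run contains at most one job of each chain. The minimum number of runs is then exactly $\scs(\mathcal S)$, and a schedule gives a common supersequence by listing the classes of its runs.

\begin{corollary}
Under the hypothesis of Theorem~\ref{thm:main1}, there is $\delta>0$ such that class sequencing with $N$ jobs cannot be approximated within $N^\delta$, even when the order is a disjoint union of chains.
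\end{corollary}

Similarly, a permutation $i_1\dots i_q$ defines the \BF{path network} with $f_{i_1}(x)=1$ and $f_{i_l}(x)=x_{i_{l-1}}$ for $l>1$. It is shown in \cite{AGRS20} that a sequence of asynchronous updates sends every state of this network to its fixed point if and only if it contains $i_1\dots i_q$ as a subsequence. So the shortest such sequence for a given list of path networks is also hard to approximate within a polynomial factor.

\section{Conclusion}\label{sec:conclusion}

We have shown that the approximation ratio of SCS is polynomial in the size of the instance, unless NP has randomized subexponential algorithms. The proof turns supersequences into a test for linear equations, and applies this test over a tower of fields. Table~\ref{table:summary} compares the bounds.

Two questions remain. The first concerns the hypothesis: {\em is SCS hard to approximate within $N^\delta$ assuming only $\mathrm P\neq\mathrm{NP}$?} Our reduction is randomized, and its exponent $\delta$ tends to zero with $\gamma$, so it does not give this. The second concerns the exponent. The value of $\delta$ obtained here is very small, and we do not know where the truth lies between it and $1/2$.

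\begin{table}[ht]
\renewcommand{\arraystretch}{1.4}
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Words & Ratio & Status & Reference\\
\hline
Arbitrary & $\min(k,q,\sqrt N)$ & achievable & folklore\\
Arbitrary & $(\log k)^c$ & hard unless NP is in quasi-polynomial time & \cite{JL95}\\
Arbitrary & $N^\delta$ & hard unless NP is in randomized subexp.\ time & Theorem~\ref{thm:main1}\\
Permutations & $N^\delta$ & hard unless NP is in randomized subexp.\ time & Theorem~\ref{thm:main2}\\
\hline
\end{tabular}
\caption{Approximation ratios for SCS}\label{table:summary}
\end{table}

\end{document}
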